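\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\MM}{\mathbb M}
\newcommand{\PP}{\mathbb P}
\newcommand{\pts}{\mathcal P}
\newcommand{\flats}{\mathcal F}
\newcommand{\vb}{{\bf V}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\eps}{\varepsilon}
\newcommand{\parag}[1]{\par\vspace{2mm}\noindent{\bf #1} }

\begin{document}

\title{A Tight Bound for Distance Quadruples in $\RR^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $n$ points in $\RR^d$, where $d\ge3$, span $O(n^{4-2/d}+Mn^3)$ quadruples $(a,b,p,q)$ with $|ab|=|pq|$. Here $M$ is the maximum number of the points on a $(d-3)$-dimensional sphere. Both terms are tight, and in $\RR^3$ the bound is $O(n^{10/3})$ for every point set.

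Bardwell-Evans and Sheffer reduced the distinct distances problem to an incidence problem with $(d-1)$-flats in $\RR^{2d-1}$. For the flats of their reduction, we prove the predicted bound on the number of $k$-rich points. No restriction on the point set is needed when $k\ge6$ or $d=3$. We also show that $n$ points in $d$-dimensional spherical or hyperbolic space span $\Omega(n^{2/d})$ distinct distances.
\end{abstract}

\section{Introduction}

The \emph{distinct distances problem} asks how few different distances can occur among $n$ points of $\RR^d$. When $d\ge3$, a cubical piece of $\mathbb Z^d$ has $O(n^{2/d})$ distances, and Erd\H os \cite{Er} conjectured that no set has asymptotically fewer. Following Elekes and Sharir \cite{ES}, one approaches the problem by bounding the number of \emph{distance quadruples}
\[ Q(\pts)=\left|\{(a,b,p,q)\in\pts^4 :\ |ab|=|pq|>0\}\right|. \]
By the Cauchy--Schwarz inequality, $\pts$ spans at least $(n^2-n)^2/Q(\pts)$ distances. In the plane, Guth and Katz \cite{GK} proved the tight bound $Q(\pts)=O(n^3\log n)$.

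Bardwell-Evans and Sheffer \cite{BES} carried this approach to $\RR^d$. They associated with $\pts$ a set $\flats_\pts$ of at most $N=n^2$ flats of dimension $d-1$ in $\RR^{2d-1}$, whose intersecting pairs correspond to distance quadruples. A point is \emph{$k$-rich} if it lies on at least $k$ of the flats. Their main theorem states that a bound of $O(N^{(2d-1)/d}/k^{2+\eps})$ on the number of $k$-rich points would imply the conjecture. They predicted the exponent $(3d-2)/d$ for $k$, noted that such bounds fail for general flats, and left open which restrictions are needed.

For many years the best bounds for distinct distances in $\RR^d$ came from a recursion of Solymosi and Vu \cite{SV}. In 2026, Tidor, Yu, and Zakharov \cite{TYZ} obtained $n^{2/3-o(1)}$ distances in $\RR^3$, and a preprint of OpenAI \cite{OAI} then obtained $\Omega(n^{2/d})$ for every $d\ge3$. These results do not settle the incidence problem, or the maximum of $Q(\pts)$. The incidence bound of \cite{TYZ} loses a factor of $n^{o(1)}$, and assumes that no curve, plane, or sphere contains too many points. The proof in \cite{OAI} starts from a hypothetical set with $o(n^{2/d})$ distances, and relies on this assumption to construct its interpolating polynomials.

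The main result of this paper is the analogue of the Guth--Katz bound in every higher dimension.

\begin{theorem}\label{th:Energy}
Let $d\ge3$ and let $\pts$ be a set of $n$ points in $\RR^d$, with at most $M$ on any $(d-3)$-dimensional sphere. Then
\[ Q(\pts)=O\left(n^{4-2/d}+Mn^3\right). \]
In particular, every set of $n$ points in $\RR^3$ satisfies $Q(\pts)=O(n^{10/3})$.
\end{theorem}

We also obtain the incidence bound predicted in \cite{BES}.

\begin{theorem}\label{th:Rich}
Let $\pts$ and $M$ be as in Theorem \ref{th:Energy}, and let $N=n^2$. For every $k\ge6$, the number of $k$-rich points of $\flats_\pts$ is
\[ O\left(\frac{N^{(2d-1)/d}}{k^{(3d-2)/d}}\right). \]
The same holds for $2\le k\le5$ when $M=O(n^{1-2/d})$, which is always the case when $d=3$.
\end{theorem}

Both theorems follow from a statement with no hypothesis on the point set. Let $\MM$ be the $d$-dimensional Euclidean, spherical, or hyperbolic space. An \emph{axis} of $b\in\MM$ is either the empty set or the set of points equidistant from three distinct points $b,b',b''$. It has codimension at least two and does not contain $b$. Given an axis $H_b$ for every $b\in\pts$, a pair of distinct points $a,b\in\pts$ is \emph{ordinary} if $a\notin H_b$ and $b\notin H_a$.

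\begin{theorem}\label{th:Main}
Let $d\ge3$ and let $\pts$ be a set of $n$ points in $\MM$. Then the axes can be chosen so that $O(n^{4-2/d})$ distance quadruples $(a,b,p,q)$ have both $(a,b)$ and $(p,q)$ ordinary.
\end{theorem}

For large $n$, every choice of axes leaves $\Omega(n^2)$ ordinary pairs (Lemma \ref{le:Ramsey}). The Cauchy--Schwarz inequality thus gives the following. Its Euclidean case is the theorem of \cite{OAI}.

\begin{corollary}\label{co:DD}
For $d\ge3$, every set of $n\ge2$ points in $d$-dimensional Euclidean, spherical, or hyperbolic space spans $\Omega(n^{2/d})$ distinct distances.
\end{corollary}

{\bf Remarks.}
(i) Both terms of Theorem \ref{th:Energy} are tight. The lattice has $Q=\Omega(n^{4-2/d})$ and $M=O(n^{1-3/d})$. For $d\ge4$ and $n^{1-2/d}\le M\le n$, we use a variant of the Lenz construction. Let $J=\lceil n/M\rceil$. In each of two orthogonal planes through the origin, take the circles around the origin of radii $\sqrt1,\ldots,\sqrt J$, and place $M$ points on each circle. This gives $\Theta(n)$ points, with at most $2M+4J=O(M)$ on any $(d-3)$-sphere. Fewer than $2J$ distances occur between the planes, so $Q=\Omega(Mn^3)$. \\
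(ii) Unlike a bound on distinct distances, Theorem \ref{th:Energy} applies to arbitrary sets of pairs. For example, any $E$ pairs among $n$ points of $\RR^3$ have $\Omega(E^2/n^{10/3})$ different lengths. \\
(iii) We do not claim that the exponent of $k$ in Theorem \ref{th:Rich} is optimal, or that Corollary \ref{co:DD} is tight in the curved spaces. The pinned version of the problem is not addressed.
\vspace{1.5mm}

To prove Theorem \ref{th:Main}, we cut out the intersection points of a set of flats by polynomials of degrees $\delta_1\le\cdots\le\delta_{2d-1}$. The first $c$ polynomials define a variety $V$, and two intersecting flats meet $V$ in dimensions $u$ and $u'$. If $u+u'<\dim V$ at every stage, then B\'ezout's theorem already gives the required bound. If equality holds at some stage, then an excess of intersections must come from large, nearly disjoint sets of matches of single isometries. We rule these out by partitioning and induction on $n$.

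Several ideas come from earlier work. Approximate complete intersections go back to Chardin and Philippon \cite{CP} and to Walsh \cite{W1,W2}. They are central in \cite{TYZ} and \cite{OAI}, and the latter also follows chains of cuts through several degree scales. Lemma \ref{le:Strata} plays the role of the flecnode arguments of \cite{GK,TYZ}. Corollary \ref{co:Coordinates}(c) is an analogue of concentration bounds in \cite{TYZ,OAI}, and the rank estimate in Lemma \ref{le:Product} has a counterpart in \cite{OAI}. Lemma \ref{le:Beck} extends a consequence of Beck's theorem \cite{Beck}, and is related to the sparse cones theorem of \cite{OAI}. No result of \cite{TYZ} or \cite{OAI} is used in our proofs.

Section \ref{sec:Prelim} contains the algebraic tools. In Section \ref{sec:Flats} we give a linear variant of the reduction of \cite{BES}. Section \ref{sec:Structure} describes sets of flats with many intersections, and Section \ref{sec:Beck} applies this description to the lines spanned by a point set. In Section \ref{sec:Proofs} we prove the three theorems.

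\section{Preliminaries: Algebraic Geometry}\label{sec:Prelim}

We write $x\lesssim y$ for $x=O(y)$, and $x\approx y$ when $x\lesssim y\lesssim x$. Implied constants depend only on the dimensions and on previously fixed constants. Varieties are complex and affine unless stated otherwise, and $\vb(\cdot)$ denotes a zero set. The degree of a variety is the sum of the degrees of its components. By B\'ezout's theorem, if $f$ does not vanish on an irreducible variety $Y$, then $Y\cap\vb(f)$ is empty or has pure dimension $\dim Y-1$, and its degree is at most $\deg f\deg Y$.

\parag{Hilbert functions.}
For $X\subset\CC^e$, let $I_T(X)$ be the space of polynomials of degree at most $T$ that vanish on $X$. Let $\HF_X(T)$ be its codimension among all polynomials of degree at most $T$. Chardin \cite{Ch} proved that a variety $V$ of pure dimension $w$ satisfies
\begin{equation}\label{eq:Chardin}
\HF_V(T)\le\deg V\binom{T+w}{w}.
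\end{equation}
We also use the zero-dimensional case of the theorem of Chardin and Philippon \cite{CP}: the isolated common zeros of polynomials of degree at most $t$ in $\CC^c$ impose independent conditions on polynomials of degree at most $ct$.

\begin{lemma}\label{le:Hilbert}
Let $V\subset\CC^e$ be a union of $w$-dimensional components of the zero set of polynomials of degree at most $t$, where $t\ge1$. Let $c=e-w$, and let $T\ge Ct$ for a sufficiently large constant $C$.\\
(a) $\HF_V(T)\gtrsim T^w\deg V$.\\
(b) There exist $g_1,\ldots,g_c\in I_T(V)$ whose differentials are independent at the generic point of every component of $V$, excluding components of total degree $O(t/T)\deg V$.
\end{lemma}
\begin{proof}
Let $V^*$ be the union of the components on which the differentials of $I_T(V)$ have rank less than $c$ everywhere. Generic elements of $I_T(V)$ have the property in (b) on all other components.

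Take generic coordinates $(z,z')\in\CC^w\times\CC^c$, set $s=\lfloor T-2ct-1\rfloor$, and take $\binom{s+w}{w}$ generic values of $z$. These values impose independent conditions in degree $s$. Above each of them $V$ has $\deg V$ points, which are isolated zeros of the given polynomials in that fiber. Each such point is separated from the others in its fiber by a polynomial of degree at most $ct$. Using the squares of these polynomials, we can prescribe the values and the $z'$-gradients at all of the points by a polynomial of degree at most $T$. At each point on $V^*$, the derivative in some nonzero $z'$-direction vanishes on all of $I_T(V)$. Thus
\[ (\deg V+\deg V^*)\binom{s+w}{w}\le\HF_V(T). \]
This proves (a), and comparing with \eqref{eq:Chardin} proves (b).
\end{proof}

\parag{Sparse sets.}
For $A\ge1$, a finite set $X\subset\CC^e$ is \emph{$A$-sparse} if every irreducible variety $Y$ satisfies $|X\cap Y|\le A^{\dim Y}\deg Y$.

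\begin{lemma}\label{le:Product}
If $X$ is $A$-sparse, then $X\times X$ is $O(A)$-sparse.
\end{lemma}
\begin{proof}
Let $X'\subseteq X$. For $0\le i\le e+1$, set $T_i=C^iA$ and $Z_i=\vb(I_{T_i}(X'))$. The dimension of $Z_i$ near a point does not increase with $i$. Thus, there exist $i$ and $w$ such that both $Z_i$ and $Z_{i+1}$ have dimension $w$ near $\gtrsim|X'|$ points of $X'$. Let $V$ be the union of the $w$-dimensional components of $Z_{i+1}$ through these points. They are also components of $Z_i$, so Lemma \ref{le:Hilbert}(a) gives
\[ \HF_{X'}(T_{e+1})\ge\HF_V(T_{i+1})\gtrsim A^w\deg V\ge|X'\cap V|\gtrsim|X'|. \]
By Edmonds' theorem \cite{Ed}, if $K$ is an integer and every subset $X'$ of a finite set of vectors has rank at least $|X'|/K$, then the set is a union of $K$ independent sets. So $X$ is a union of $O(1)$ sets that impose independent conditions in degree $T_{e+1}$. A product of two of these sets does so in degree $2T_{e+1}$. The lemma now follows from \eqref{eq:Chardin}.
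\end{proof}

\parag{Frames.}
A \emph{frame} of length $c$ for a finite set $X\subset\CC^e$ consists of integers $1=\delta_0\le\delta_1\le\cdots\le\delta_c$ and polynomials $f_j\in I_{\delta_j}(X)$, such that $\vb(f_1,\ldots,f_c)$ has dimension $e-c$ near every point of $X$. For $j\le c$, let $V_j$ be the union of the components of $\vb(f_1,\ldots,f_j)$ that meet $X$. It has pure dimension $e-j$ and degree at most $\delta_1\cdots\delta_j$.

When $c=e$, every variety $Y$ of pure dimension $w$ satisfies
\begin{equation}\label{eq:FrameCount}
|X\cap Y|\le\deg Y\prod_{j>e-w}\delta_j.
\end{equation}
Indeed, suppose that $Y$ is irreducible, meets $X$, and has $w\ge1$. Then one of $f_1,\ldots,f_{e-w+1}$ does not vanish on $Y$, and we use induction on $w$. A frame is \emph{tight} if $c=e$ and $|X|\gtrsim\delta_1\cdots\delta_e$.

\begin{lemma}\label{le:Frame}
Fix $\eta>0$. Every nonempty finite set $X\subset\CC^e$ has a subset $X'$ with a tight frame, such that $|X'|\gtrsim\lambda^{-\eta}|X|$ for $\lambda=|X|^{1/e}/\delta_1$.
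\end{lemma}
\begin{proof}
Let $\theta_j=(e+1-j)\theta$, where $\theta$ is chosen so that $\sum_{j=1}^e\theta_j=\eta$. Let $K$ be a large constant. To a frame of length $c$ for a subset $X'$ we assign the value
\[ \Psi=K^c\,|X'|\prod_{1\le j\le c}\delta_j^{-\theta_j}\prod_{c<j\le e}\tau^{-\theta_j},\qquad\text{where }\ \tau=\left(\frac{|X|}{\delta_1\cdots\delta_c}\right)^{1/(e-c)}. \]
Dividing one of $\delta_1,\ldots,\delta_c$ by $L\ge1$ multiplies $\Psi$ by at least $L^\theta$. Choose a subset and a frame that maximize $\Psi$.

We claim that for $\kappa>0$ and $0\le j\le c$, every $X''\subseteq X'$ with $|X''|\ge\kappa|X'|$ satisfies
\begin{equation}\label{eq:Stable}
\HF_{X''}(\delta_j)\gtrsim_\kappa\delta_1\cdots\delta_j\cdot\delta_j^{e-j},
\end{equation}
with a constant independent of $K$. By \eqref{eq:Chardin}, this implies that a variety of pure dimension $e-j$ containing $X''$ has degree $\gtrsim_\kappa\delta_1\cdots\delta_j$.

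We use induction on $j$, the case $j=0$ being trivial. Let $T=\lfloor(\kappa/2)^{1/\theta}\delta_j\rfloor$. If $T<C\delta_{j-1}$, then \eqref{eq:Stable} follows from the case $j-1$. Otherwise, let $V^*$ be the union of the components of $V_{j-1}$ on which all of $I_T(X'')$ vanishes. For generic $f\in I_T(X'')$, the polynomials $f_1,\ldots,f_{j-1},f$ form a frame for $X''\setminus V^*$. We extend it to length $c$ by taking a generic combination of $f_1,\ldots,f_i$ as the $i$th polynomial. This replaces $\delta_j$ by $T$ and keeps the other degrees. By maximality, $|X''\setminus V^*|\le\kappa|X'|/2$. The induction hypothesis now gives $\deg V^*\gtrsim_\kappa\delta_1\cdots\delta_{j-1}$. Since $\HF_{X''}(T)\ge\HF_{V^*}(T)$, Lemma \ref{le:Hilbert}(a) yields \eqref{eq:Stable}.

Suppose that $c<e$. By \eqref{eq:Stable} with $j=c$, we have $\tau\gtrsim\delta_c$. Let $T=\lceil C'\tau\rceil$ for a large constant $C'$ independent of $K$. Let $V^*$ be the union of the components of $V_c$ on which all of $I_T(X')$ vanishes. Then $T^{e-c}\deg V^*\lesssim\HF_{X'}(T)\le|X|$, so $\deg V^*\lesssim\delta_1\cdots\delta_c/C'$. By the claim, $V^*$ contains at most half of $X'$. A generic element of $I_T(X')$ extends the frame on $X'\setminus V^*$, with $\delta_{c+1}=T$. This multiplies $\Psi$ by $\Omega(K)$, which is a contradiction.

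Thus $c=e$, and the frame is tight by \eqref{eq:Stable}. Comparing with the empty frame for $X$ gives $K^e|X'|\delta_1^{-\eta}\ge|X|^{1-\eta/e}$.
\end{proof}

\parag{Strata.}
Let $V\subset\CC^e$ be irreducible of codimension $c$, and let $g_1,\ldots,g_c\in I_t(V)$ have independent differentials at its generic point. A polynomial in $(x,y)\in\CC^e\times\CC^l$ is \emph{light} if it has degree $O(t)$ in $x$ and degree $O(1)$ in $y$. A subset of $V\times\CC^l$ is \emph{light} if it is defined by a Boolean combination of $O(1)$ light equations. A \emph{stratum} is a light set
\[ \{(x,y)\in V\times\CC^l:\ E_1=\cdots=E_s=0,\ E_0\ne0\} \]
on which $dg_1,\ldots,dg_c$ are independent and the $y$-gradients of $E_1,\ldots,E_s$ are independent.

A stratum is smooth, and its projection to $V$ is a submersion. Its irreducible components are therefore disjoint, and each dominates $V$. There are $O(1)$ of them, since the fibers over $V$ have bounded complexity.

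\begin{lemma}\label{le:Strata}
For every light set $\Lambda$ there exists a polynomial $g(x)$ of degree $O(t)$, not vanishing on $V$, such that $\Lambda\cap\{g\ne0\}$ is a union of $O(1)$ strata. We may also require that the projection of each stratum to $\CC^l$ has constant rank.
\end{lemma}
\begin{proof}
Regard the polynomials that define $\Lambda$ as polynomials in $y$, and let $\alpha(x)\in\CC^a$ be the vector of their coefficients. Replacing the coefficients by variables gives a constructible set in $\CC^a\times\CC^l$, which is one of $O(1)$ sets that do not depend on $V$ or $t$.

Consider the fiber of this set over the generic point of an irreducible subvariety of $\CC^a$. In characteristic zero, this fiber is a finite union of smooth sets of the form $\{E_1=\cdots=E_s=0\ne E_0\}$, with independent $y$-gradients. This description remains valid over a dense open part of the subvariety. By Noetherian induction, $\CC^a$ is a finite union of locally closed sets, over each of which there is such a description by fixed polynomials.

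The map $\alpha$ takes the generic point of $V$ into one of these sets. It then takes $V\setminus\vb(b\circ\alpha)$ into that set, for one of finitely many fixed polynomials $b$, where $b\circ\alpha$ does not vanish on $V$. Let $g$ be the product of $b\circ\alpha$ and a Jacobian minor of $g_1,\ldots,g_c$ that does not vanish on $V$. Substituting $\alpha(x)$ proves the first assertion.

On a stratum, the rank of the projection to $\CC^l$ is determined by the rank of the $x$-gradients of $g_1,\ldots,g_c,E_1,\ldots,E_s$. The locus where it has a given value is thus light, and we apply the first assertion to it. The resulting strata of full dimension are open in the original stratum, so they have constant rank. We repeat this for the strata of smaller dimension, at most $l$ times, and multiply the polynomials $g$.
\end{proof}

\section{From distances to flats}\label{sec:Flats}

From now on $d\ge3$. We regard $\MM$ as a hyperplane, the unit sphere, or a sheet of the hyperboloid in $\RR^{d+1}$. In these models, isometries are restrictions of invertible affine maps, metric spheres are cut out by polynomials of degree at most two, and axes are cut out by flats. Every distance-preserving map between subsets of $\MM$ extends to an isometry.

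Let $\omega$ be the standard quadratic form of signature $(d,d)$, extended to $\CC^{2d}$. A pair of distinct points $y,y'$ is \emph{null} if $\omega(y-y')=0$. A \emph{clique} is a set all of whose pairs are null. By polarization, the affine span of a clique is a clique. Pairs are ordered unless stated otherwise.

\begin{lemma}\label{le:Embed}
Let $\pts\subset\MM$ be $A$-sparse. There exist $S\subseteq\pts^2$ and an embedding of $S$ in $\RR^{2d}$ as an $O(A)$-sparse set, such that distinct points $(a,p),(b,q)\in S$ form a null pair if and only if $|ab|=|pq|$. Moreover, $S$ has at least $(Q(\pts)-|\pts|^2)/4$ null pairs.
\end{lemma}
\begin{proof}
In the Euclidean case we take $S=\pts^2$ and $\omega(a,p)=\|a\|^2-\|p\|^2$, and apply Lemma \ref{le:Product}.

In the other cases, $\MM$ lies on a quadric $\langle a,a\rangle=\pm1$. The form $\langle a,a\rangle-\langle p,p\rangle$ has signature $(d+1,d+1)$ and vanishes on $\pts^2$. The vectors $(a,p)$ and $(b,q)$ are orthogonal exactly when $|ab|=|pq|$. Choose real coordinates $(z_0,z,z_\infty)$ in which the form is $\omega(z)-2z_0z_\infty$ and $z_0$ vanishes nowhere on $\pts^2$. The map $z/z_0$ turns orthogonal pairs into null pairs, and identifies only opposite vectors. Let $S$ contain one point of each fiber of this map on $\pts^2$.

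The preimage of an irreducible variety $Y$ lies in the cone over $\{(1,z,\omega(z)/2):z\in Y\}$, and also in the hypersurface $\langle a,a\rangle=\pm1$, which contains no cone. It therefore lies in a variety of dimension $\dim Y$ and degree $O(\deg Y)$. Lemma \ref{le:Product} completes the proof.
\end{proof}

A clique of $S$ lies in the graph of an isometry, so it has at most $|\pts|$ points.

\parag{Generic projections.}
Let $\KK\subset\CC$ be the algebraic closure of the field generated by the coordinates of $S$. The $d$-dimensional isotropic subspaces of $\omega$ form two irreducible families. We say that such a subspace $G$ is \emph{generic} if it is a generic point of its family over $\KK$. Since $\KK$ is countable and $\omega$ has signature $(d,d)$, there exist real generic subspaces.

The group $\mathrm{SO}(\omega)$ acts transitively on the quadric $\{\omega=0\}\subset\PP^{2d-1}$, in which $\PP(G)$ has codimension $d-1$. A dimension count gives the following for generic $G$.
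\begin{quote}
$(*)$ The space $\PP(G)$ misses every subvariety of the quadric that is defined over $\KK$ and has dimension at most $d-2$.
\end{quote}
In particular, if a subspace $U$ is defined over $\KK$ and $\dim U\le d$, then $G\cap U=0$ unless $U$ is isotropic of dimension $d$. So the projection along $G$ is injective on every line and 2-flat spanned by $S$.

The next lemma lifts a variety from a generic projection, in the spirit of Laudal's lemma \cite{La}.

\begin{lemma}\label{le:Projection}
Let $S\subset\CC^{2d}$ be an $A$-sparse set of at most $A^d$ points, whose cliques have at most $A^{d-1}$ points. Let $\pi:\CC^{2d}\to\CC^d$ be a linear map whose kernel $G$ is generic. Then $\pi(S)$ is $O(A)$-sparse.
\end{lemma}
\begin{proof}
Let $Y$ be irreducible and let $X=\pi(S)\cap Y$. We prove that $|X|\lesssim A^{\dim Y}\deg Y$ by induction on $\dim Y$. The case of a point is trivial.

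Let $T_i=C^iA$ for a large constant $C$. The largest dimension of a component of $\vb(I_{T_i}(Y))$ that contains $Y$ does not increase with $i$. Thus, for some $i\le d$, one irreducible variety $V\supseteq Y$ is a component for both $t=T_i$ and $T=T_{i+1}$. Let $w=\dim V$. Since $I_T(V)=I_T(Y)$, Lemma \ref{le:Hilbert}(a) and \eqref{eq:Chardin} give
\[ A^w\deg V\lesssim A^{\dim Y}\deg Y. \]
It suffices to prove that $|X|\lesssim A^w\deg V$. This is immediate when $w=d$, so assume that $w<d$.

Fix a small constant $\kappa>0$. A polynomial of degree at most $T$ that does not vanish on $V$ does not vanish on $Y$. If it vanishes on $\kappa|X|$ points of $X$, then we are done by induction. We may thus assume that this never happens. By Lemma \ref{le:Hilbert}(b), we can define strata over $V$ using polynomials $g_j$ of degree $O(t)$. When $C$ is large, the polynomials $g$ arising below from Lemma \ref{le:Strata} have degree at most $T$, so each costs at most $\kappa|X|$ points.

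Apply Lemma \ref{le:Strata} to $\{(x,y)\in V\times\CC^{2d}:x=\pi y\}$. Some component $\Sigma$ of a stratum contains $\gtrsim|X|$ points $(\pi y,y)$ with $y\in S$. Let $E$ be one of the equations $g_j$ or $E_j$ of this stratum, and let $\partial$ be a derivation of $\CC$ over $\KK$. Applying $\partial$ to the coefficients of $E(\pi y,y)$ gives $E'(\pi y,y)$, where
\[ E'(x,y)=(\partial E)(x,y)+\nabla_xE(x,y)\cdot(\partial\pi)y. \]
The polynomial $E'$ is light. It vanishes at our points of $\Sigma$, since $\partial y=0$ for $y\in S$. If it does not vanish on $\Sigma$, then we add the equation $E'=0$ and apply Lemma \ref{le:Strata} again. This places $\gtrsim|X|$ of the points in a component of a stratum of smaller dimension. After at most $d$ steps, every such $E'$ vanishes on $\Sigma$.

Let $W\subset\CC^{2d}$ be the closure of the projection of $\Sigma$. The polynomials $E(\pi y,y)$ generate the ideal of $W$ at its generic point, so this ideal is preserved by every $\partial$. The coefficients of its reduced Gr\"obner basis are then killed by every $\partial$, which means that $W$ is defined over $\KK$. We also know that $W$ dominates $V$ and that $|X|\lesssim|S\cap W|$.

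Suppose that $\dim W=w$. Then the generic fiber of $W\to V$ has $O(1)$ points. By $(*)$, the projective closure of $W$ misses the center $\PP(G)$ of the projection. Thus $\deg W\lesssim\deg V$, and we are done because $S$ is sparse.

Suppose that $\dim W>w$, and let $U$ be the tangent space at a smooth $\KK$-point of $W$. The restriction of $\pi$ to $U$ is neither injective nor surjective. By $(*)$, the space $U$ is isotropic of dimension $d$, and $w=d-1$. (A space of larger dimension would contain a non-isotropic $d$-dimensional subspace.) Such points are dense, so a local parametrization $\phi$ of $W$ has derivatives satisfying $\omega(\phi_j,\phi_k)=0$. Then $\omega(\phi_{ij},\phi_k)$ is symmetric in $i,j$ and antisymmetric in $j,k$, and hence zero. It follows that $\phi_{ij}\in U^\perp=U$, so $W$ is an isotropic flat. We conclude that $|S\cap W|\le A^{d-1}=A^w$.
\end{proof}

\parag{The flats $F_y$.}
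Let $r\ge1$, and consider points $y=(m,v)\in\CC^{r+1}\times\CC^{r+1}$ with the form $\omega=m\cdot v$. Write $m=(\bar m,m_*)$, and call $m_*\in\CC$ the \emph{height} of $m$ and of $y$. For $\sigma,\beta\in\CC^r$, let $\ell_{\sigma,\beta}$ be the line $\{(\beta+\tau\sigma,\tau):\tau\in\CC\}$. We define the $r$-flat
\[ F_y=\{(\sigma,\beta,s)\in\CC^{2r+1}:\ \beta=\bar m-m_*\sigma,\ \ s=v\cdot(\sigma,1)\}. \]
A point of $F_y$ records a line through $m$ and the component of $v$ along that line.

If $y$ and $y'$ have different heights, then the direction spaces of $F_y$ and $F_{y'}$ meet only at $0$. The two flats intersect if and only if the pair is null. We then denote their common point by $x(y,y')$.

\begin{corollary}\label{co:Coordinates}
Let $S\subset\RR^{2d}$ be as in Lemma \ref{le:Projection}, and let $r=d-1$. There exist real coordinates $(m,v)$ with $\omega=m\cdot v$ and the following properties.\\
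(a) The points of $S$ have distinct heights, and $m(S)$ is $O(A)$-sparse.\\
(b) Null pairs of $S$ that span distinct lines have distinct points $x(y,y')$.\\
(c) A nonzero polynomial of degree $t$ vanishes on $O(tA^{d-1})$ of the flats $F_y$ with $y\in S$.
\end{corollary}
\begin{proof}
Choose coordinates in which $G=\{m=0\}$ is generic. A linear change of $m$, with the dual change of $v$, makes the heights distinct. Part (a) follows from Lemma \ref{le:Projection}. Part (b) holds because non-collinear triples of $S$ have non-collinear images.

For (c), fix $\sigma$ generic over all of the preceding data. The polynomial restricts to a nonzero polynomial in $(\beta,s)$. If it vanishes on $F_y$, then the restriction vanishes at $\pi_\sigma(y)=(\bar m-m_*\sigma,\ v\cdot(\sigma,1))$. The kernel of $\pi_\sigma$ is the second $d$-dimensional isotropic subspace through the hyperplane $\{v\cdot(\sigma,1)=0\}$ of $G$. A generic hyperplane of a generic $G$ is a generic isotropic subspace of dimension $d-1$. So this kernel is also generic, and Lemma \ref{le:Projection} applies to $\pi_\sigma$.
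\end{proof}

\section{The structure of sets with many intersections}\label{sec:Structure}

In this section we show that an excess of intersections among the flats $F_y$ is caused by nearly disjoint cliques. The parameter $c_0$ below allows two applications, one in each of the following sections.

\begin{theorem}\label{th:Structure}
Let $S\subset\CC^{2r+2}$ be a set of $N$ points with distinct heights, such that $m(S)$ is $A$-sparse. Let $\Gamma$ be a set of null pairs of $S$ with distinct points $x(y,y')$, and assume that the set $X$ of these points has a tight frame $(f_j,\delta_j)$. Let $N_1$ be the number of $y\in S$ for which $f_1$ vanishes on $F_y$, and let $c_0\in\{0,2\}$.

Then there exist $t$ with $\delta_1\le t\lesssim\delta_{c_0}N^2/|X|$ and an integer $0\le u\le r-c_0/2$ such that the following holds for
\[ B=\max\{t,A\}\qquad\text{and}\qquad\Delta=N_1t^{r-u}B^u+N\delta_1B^{r-1}. \]
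Either $|X|\lesssim\Delta$, or $u\ge1$ and there exist cliques $S_i\subseteq S$ with these properties.\\
(i) $|S_i|\gtrsim B^u|X|/\Delta$ and $\sum_i|S_i|^2\gtrsim|X|$.\\
(ii) Each $S_i$ contains a pair of $\Gamma$, and $m(S_i)$ spans a $(u+1)$-flat $\Pi_i$.\\
(iii) There exists a polynomial $h_i(\sigma,\beta)$ of degree $O(t)$ that does not vanish on all lines of $\Pi_i$. It does vanish on the line through $m(y)$ and $m(y')$ whenever distinct $y,y'\in S_i$ both lie in another $S_j$.
\end{theorem}
\begin{proof}
Let $e=2r+1$, and fix large constants $K_0$ and $K$, in this order. An index $1\le c<e$ is a \emph{gap} if $\delta_{c+1}\ge K\delta_c$.

\parag{Removing special points.}
For each gap $c$, apply Lemma \ref{le:Hilbert}(b) to $V_c$ with $T=K_0\delta_c$, and discard the points of $X$ on the excluded components. For every other component $V$, apply Lemma \ref{le:Strata} to
\[ \{(x,y)\in V\times\CC^{2r+2}:\ x\in F_y\}. \]
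Let $g_V$ be the resulting polynomial, and discard the points of $V\cap\vb(g_V)$. Since $g_V$ is divisible by a Jacobian minor, it vanishes wherever $V$ meets another component of $V_c$. By \eqref{eq:FrameCount} and tightness, the discarded fraction of $X$ is $O(1/K_0)+O_{K_0}(1/K)\le1/2$.

\parag{Chains inside the flats.}
For each remaining point $x=x(y,y')$, we construct irreducible varieties
\[ F_y=Z_0\supseteq Z_1\supseteq\cdots\supseteq Z_e=\{x\}. \]
To \emph{cut} $Z$ by a polynomial $f$ is to replace it with a component of $Z\cap\vb(f)$ through $x$. We obtain $Z_c$ by cutting $Z_{c-1}$ by $f_c$. If $c$ is a gap, then the result lies in a unique component $V$ of $V_c$. In this case we also choose a stratum over $V$ that contains $(x,y)$, and cut by its equations $E_1(\cdot,y),\ldots,E_s(\cdot,y)$. Near $x$, the variety $Z_c$ then lies in the fiber of this stratum over $y$. We construct $Z'_c\subseteq F_{y'}$ in the same way.

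After passing to $\gtrsim|X|$ points, the dimensions $u_c=\dim Z_c$ and $u'_c=\dim Z'_c$ do not depend on $x$. At stage $c$, a given variety can be cut by only $O(1)$ polynomials, each of degree $O(\delta_c)$. Thus, for a fixed $y$, the distinct varieties $Z_c$ have total degree
\begin{equation}\label{eq:Chain}
\lesssim\prod_{j=1}^c\delta_j^{u_{j-1}-u_j},
\end{equation}
and similarly for $y'$.

Set $\gamma_c=e-c-u_c-u'_c$, so that $\gamma_0=1$. At a gap, the fibers of the two strata are smooth subvarieties of $V\cap F_y$ and $V\cap F_{y'}$ near $x$. Their tangent spaces are independent subspaces of $T_xV$, so $\gamma_c\ge0$. If $\gamma_c=0$, then the fibers have dimensions exactly $u_c$ and $u'_c$.

We apply \eqref{eq:Chain} with $c=e$ on both sides, and also recall that the frame is tight. This gives
\[ |X|^2\lesssim N^2\prod_{c=0}^{e-1}\left(\frac{\delta_{c+1}}{\delta_c}\right)^{u_c+u'_c}\qquad\text{and}\qquad\prod_{c=0}^{e-1}\left(\frac{\delta_{c+1}}{\delta_c}\right)^{e-c}\lesssim|X|. \]
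Combining the two, we obtain
\begin{equation}\label{eq:Key}
\prod_{c=0}^{e-1}\left(\frac{\delta_{c+1}}{\delta_c}\right)^{\gamma_c}\lesssim\frac{N^2}{|X|}.
\end{equation}

From now on, let $c$ be the first gap with $c\ge c_0$ and $\gamma_c=0$. If there is no such gap, let $c=e$. Set $t=\delta_c$. In \eqref{eq:Key}, a positive index that is not a gap contributes a factor $\approx1$. Hence $t\lesssim\delta_{c_0}N^2/|X|$.

We drop the subscript $c$ from $Z_c,Z'_c,u_c,u'_c$, and assume by symmetry that $u\le u'$. Since $u+u'=e-c$, we have $u\le r-c_0/2$. Let $D$ be the sum of $\deg Z$ over the distinct pairs $(y,Z)$, plus the sum of $\deg Z'$ over the distinct pairs $(y',Z')$. If $f_1$ does not vanish on a flat, then the dimension drops at the first stage. Thus \eqref{eq:Chain} gives
\begin{equation}\label{eq:D}
DB^u\lesssim\Delta.
\end{equation}
If $u=0$, then $|X|\lesssim D\lesssim\Delta$. We may therefore assume that $u\ge1$, and so $c$ is a gap.

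\parag{The geometry at the gap.}
Fix $x=x(y,y')$ and its component $V$, which has dimension $u+u'$. Let $\Sigma\ni(x,y)$ and $\Sigma'\ni(x,y')$ be the components of the chosen strata. Let $W$ be the closure of the image of $\Sigma'$ in $\CC^{2r+2}$, and let $Y$ be the closure of $m(W)$. Note that $Y$ depends only on $\Sigma'$ and contains $m(y')$.

The preimage of $Z$ under the submersion $\Sigma'\to V$ has dimension $\dim\Sigma'-u'=\dim W$. Near $(x,y')$ it projects injectively to $W$, since $F_y$ meets a flat of another height at most once. So a component of this preimage dominates both $Z$ and $W$. That is,
\begin{quote}
$(**)$ A generic $z\in W$ forms a null pair with $y$, and $(x(y,z),z)\in\Sigma'$. The resulting points $x(y,z)$ form a dense subset of $Z$.
\end{quote}
We identify $F_y$ with the space of directions $\sigma$. Then the projection from $m(y)$ is a dominant rational map $Y\dashrightarrow Z$.

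A \emph{sheet} is a variety of the form $\{(\sigma,\beta,\phi(\sigma,\beta)):\ell_{\sigma,\beta}\subseteq\Pi\}$, where $\Pi$ is a $(u+1)$-flat and $\phi$ is a polynomial of degree at most two.

\begin{lemma}\label{le:Sheet}
If $Y\dashrightarrow Z$ is not birational, then $V$ is a sheet.
\end{lemma}
\begin{proof}
By $(**)$, for a generic $x_1\in Z$ there exist $(x_1,z_1),(x_1,z_2)\in\Sigma'$ such that $y,z_1,z_2$ have distinct heights. We also have $(x_1,y)\in\Sigma$. Submersions are open, so every $x_2\in V$ near $x_1$ lies on three such flats, with distinct heights $\tau_1,\tau_2,\tau_3$. The corresponding fibers have pairwise independent tangent spaces $U_1,U_2,U_3\subset T_{x_2}V$, of dimensions $u,u',u'$. This forces $u=u'$ and $U_3\subset U_1\oplus U_2=T_{x_2}V$.

In the coordinates $(\sigma,\beta)$, the space $U_j$ projects onto $\{(\xi,-\tau_j\xi):\xi\in L_j\}$, for a $u$-dimensional space $L_j$. When we write a vector of $U_3$ as a sum of vectors of $U_1$ and $U_2$, their $\sigma$-parts are nonzero multiples of its $\sigma$-part. So the three spaces $L_j$ equal a common space $L$, and $T_{x_2}V$ projects isomorphically onto $L\times L$.

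It follows that the lines of $V$ form a $2u$-dimensional family, and that the map $(x_2,\tau)\mapsto(\beta+\tau\sigma,\tau)$ has rank $u+1$. The lines thus sweep out an irreducible variety $\Pi$ of dimension $u+1$. The pairs of points on a common line form a family of dimension $2u+2$. So two generic points of $\Pi$ are joined by a line inside $\Pi$, and $\Pi$ is a flat.

Since $u=u'$, the argument for $(**)$ also applies with $(x,y)$ replaced by any point of $\Sigma'$ near $(x_1,z_1)$. Hence $W$ is a clique, and so is its affine span $\widehat W$. Every $x_2=(\sigma,\beta,s)$ near $x_1$ equals $x(z,z')$ for some $z,z'\in W$. In particular $\Pi\subseteq m(\widehat W)$, so there exists an affine map $\psi:\Pi\to\widehat W$ with $m\circ\psi=\mathrm{id}$. One of $z,z'$ has nonzero height, and it forms a null pair with $\psi(\beta,0)$. Therefore $s=v(\psi(\beta,0))\cdot(\sigma,1)$, which has degree at most two.
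\end{proof}

\parag{Components that are not sheets.}
For a point on such a component, Lemma \ref{le:Sheet} and the degree formula for a projection give $\dim Y=u$ and
\[ \deg Z=\deg Y-\mult_{m(y)}Y. \]
Any $u+2$ affinely independent points $m_j$ satisfy $\deg Y\le\sum_j(\deg Y-\mult_{m_j}Y)$. To see this, project $Y$ generically onto a hypersurface in $\PP^{u+1}$. This keeps the degree and does not decrease the multiplicities. Take the images of the $m_j$ as the coordinate points. The equation of the hypersurface then has degree at most $\deg Y-\mult_{m_j}Y$ in the $j$th variable, and the inequality follows.

For a fixed $\Sigma'$, the points $m(y)$ with $\deg Z<\deg Y/(u+2)$ therefore lie in a $u$-flat. Among such pairs, each triple $(y',Z',\Sigma')$ allows at most $A^u$ choices of $y$. Among the other pairs, each triple $(y,Z,\Sigma')$ allows at most $A^u\deg Y\lesssim A^u\deg Z$ choices of $y'$. Either of $Z$ and $Z'$ determines $V$, which leaves $O(1)$ choices of $\Sigma'$. So the components that are not sheets contain $O(DA^u)=O(\Delta)$ of our points.

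\parag{Sheets.}
Assume that $|X|/\Delta$ exceeds a large constant. Then $\gtrsim|X|$ of our points lie on sheets, and $u=u'$. For the $i$th sheet, with flat $\Pi_i$ and polynomial $\phi_i$, let $S_i$ consist of the endpoints of the corresponding pairs.

For $y\in S_i$, the flat $F_y$ meets the sheet in dimension $u$. So $m(y)\in\Pi_i$, and $F_y$ contains every point of the sheet whose line passes through $m(y)$. It follows that $S_i$ is a clique, and that $x(y,y')$ lies on the sheet for all distinct $y,y'\in S_i$. Property (iii) holds with $h_i=g_V(\sigma,\beta,\phi_i(\sigma,\beta))$, where $V$ is the sheet.

We have $\sum_i|S_i|\le D$ and $\sum_i|S_i|^2\gtrsim|X|$. The second bound survives when we discard the cliques of size below a small constant times $|X|/D$. By \eqref{eq:D}, the remaining cliques satisfy (i). They have more than $A^u$ points, so $m(S_i)$ spans $\Pi_i$.
\end{proof}

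\section{Lines spanned by a sparse set}\label{sec:Beck}

To use property (iii) of Theorem \ref{th:Structure}, we need to know that $h_i$ vanishes on few of the lines spanned by a large subset of $m(S_i)$. In this section we use the fact that the points are real.

We rely on two standard results. By the Szemer\'edi--Trotter theorem \cite{ST}, for $N$ real points there are $O(N^2/k^3+N/k)$ lines with at least $k\ge2$ of the points. By Matou\v sek's partition theorem \cite{Ma}, for $1\le R\le N$ and $e\ge2$, a set of $N$ points in $\RR^e$ can be split into parts of size $\approx N/R$, such that every hyperplane meets $O(R^{1-1/e})$ of the parts that it does not contain.

\begin{lemma}\label{le:Beck}
For every $r\ge1$ and $\eps>0$ there exists $K$ with the following property. Let $S\subset\RR^{r+1}$ be an $A$-sparse set of $N\ge KA^r$ points with distinct heights, and let $h(\sigma,\beta)$ be a nonzero polynomial of degree at most $A$. Then at most $\eps N^2$ pairs of $S$ span a line on which $h$ vanishes.
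\end{lemma}
\begin{proof}
We use induction on $r$. Assume that the conclusion fails. The constants below may depend on $\eps$, but not on $K$.

Call a hyperplane \emph{heavy} if it contains at least $2\sqrt{NA^{r-1}}$ points of $S$, and let $J=\sqrt{N/A^{r-1}}$. Two hyperplanes share at most $A^{r-1}$ points. In any collection of at most $J+1$ heavy hyperplanes, each has at least half of its points on no other, so their sizes sum to at most $2N$. It follows that there are at most $J$ heavy hyperplanes in total. They contain at most $2NA^r\le2N^2/K$ pairs.

Every line contains at most $A\le N/K$ points. By the Szemer\'edi--Trotter theorem, $O(N^2/k+N^2/K)$ pairs lie on lines with at least $k$ points. Taking $k$ to be a large constant, we find $\approx N^2$ pairs that span distinct lines on which $h$ vanishes, none of them in a heavy hyperplane.

Apply Lemma \ref{le:Frame} to these lines, as points of $\CC^{2r}$, with $\eta=1/(10r+10)$. We get a set $X$ with $|X|\gtrsim\lambda^{-\eta}N^2$, and a tight frame whose first degree is $\delta\approx N^{1/r}/\lambda$. Applying \eqref{eq:FrameCount} to $\vb(h)$ gives $\delta\lesssim A$. Hence
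\[ K^{1/r}\lesssim\lambda\lesssim N^{1/r}. \]

Give every point of $S$ the coordinate $v=0$. Then all pairs are null, and $X$ lies in the hyperplane $s=0$ of $\CC^{2r+1}$. Placing $s$ first in the frame gives a tight frame with $\delta_1=1$ and $\delta_2=\delta$. Theorem \ref{th:Structure} with $c_0=2$ gives $u\le r-1$ and $t\lesssim\lambda^{\eta-1}N^{1/r}$. Thus $B\lesssim N^{1/r}$ and
\[ \Delta\le2NtB^{r-1}\lesssim\lambda^{\eta-1}N^2\lesssim\lambda^{2\eta-1}|X|. \]
When $K$ is large, the second alternative of the theorem must hold. This is impossible when $r=1$. For $r\ge2$, we obtain sets $S_i$ with $|S_i|\gtrsim\lambda^{1-2\eta}B^u$.

Apply the partition theorem with $R=\lambda^{1/3}$. By property (ii), each $S_i$ lies in a real hyperplane that is not heavy. This hyperplane has at most $2N^{1-1/(2r)}\lesssim\lambda^{-1/2}N$ points, so it contains no part. Thus $S_i$ is split into $O(R^{r/(r+1)})$ pieces. At least half of $S_i$ lies in pieces $S'$ of size $\gtrsim|S_i|/R\gtrsim\lambda^{1/3}B^u$.

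Identify the real points of $\Pi_i$ with $\RR^{u+1}$ by a height-preserving affine map. The induction hypothesis applies to $S'$ and $h_i$, with $O(B)$ in place of $A$. By property (iii), at least $|S'|^2/2$ pairs of $S'$ lie in no other $S_j$. Counting the pairs that lie in a common part, and using the Cauchy--Schwarz inequality, we get
\[ \frac{N^2}{R}\gtrsim R^{-r/(r+1)}\sum_i|S_i|^2\gtrsim R^{-r/(r+1)}\lambda^{-\eta}N^2. \]
That is, $\lambda^{1/(3r+3)}\lesssim\lambda^\eta$. This is false when $K$ is large.
\end{proof}

\section{Distance quadruples}\label{sec:Proofs}

\subsection{Ordinary pairs and cliques}

\begin{lemma}\label{le:Ramsey}
There exist constants $n_0$ and $\kappa_0>0$ with the following property. Let $n\ge n_0$, and let $a_1,\ldots,a_n$ and $p_1,\ldots,p_n$ be two sequences, each of distinct points of $\MM$, with an axis chosen for every term. Then for at least $\kappa_0n^2$ pairs $(i,j)$, both $(a_i,a_j)$ and $(p_i,p_j)$ are ordinary.
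\end{lemma}
\begin{proof}
By averaging, it suffices to find one such pair among any $n_0$ indices. If there is none, color each pair $i<j$ by one of the four relations $a_i\in H_{a_j}$, $a_j\in H_{a_i}$, $p_i\in H_{p_j}$, $p_j\in H_{p_i}$ that it satisfies. Ramsey's theorem gives $d+3$ indices all of whose pairs have one color. In increasing or decreasing order, each of the corresponding points lies outside a flat that contains the preceding ones. This gives $d+3$ affinely independent points in $\RR^{d+1}$, which is impossible.
\end{proof}

Let $Q^*(\pts)$ be the minimum, over all choices of axes, of the number of quadruples in Theorem \ref{th:Main}. Fix $n_1$, and let $\Phi$ be the maximum of $Q^*(\pts)/|\pts|^{4-2/d}$ over sets of at most $n_1$ points. Our goal is to bound $\Phi$ independently of $n_1$.

Let $\pts$ have $n\le n_1$ points. We call two distinct points $(a,p),(b,q)\in\pts^2$ null when $|ab|=|pq|$, in agreement with Lemma \ref{le:Embed}. Consider disjoint parts $\pts_\alpha\subseteq\pts$ of size $O(n/R)$, each with its own optimal axes. A null pair is \emph{short} if $(a,b)$ is an ordinary pair of some part and $(p,q)$ is an ordinary pair of some part. By the Cauchy--Schwarz inequality, the number of short pairs is at most
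\begin{equation}\label{eq:Short}
\Big(\sum_\alpha Q^*(\pts_\alpha)^{1/2}\Big)^2\lesssim\Phi\,n^{4-2/d}R^{-2+2/d}.
\end{equation}
We will choose the parts so that about $1/R$ of the pairs in a large clique are short. This exceeds the factor $R^{-2+2/d}$ because $d\ge3$.

We use two more known results. The polynomial partitioning theorem \cite{GK} states that for $n$ points in $\RR^j$ and $D\ge1$, there exists a nonzero polynomial of degree at most $D$ such that every connected component of the complement of its zero set contains $O(n/D^j)$ of the points. These components are called \emph{cells}. Next, consider a real variety in $\RR^{d+1}$ of dimension at most $j$, defined by polynomials of degree at most $D'\le D$. By Barone and Basu \cite{BB}, removing from it the zero set of a polynomial of degree at most $D$ leaves $O((D')^{d+1-j}D^j)$ connected components. We combine these results in several levels, as in \cite{MP}.

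\begin{lemma}\label{le:Cliques}
There exist constants $\gamma>0$ and $\rho_0$ such that the following holds for $\rho\ge\rho_0$. Let $S_i\subseteq\pts^2$ be cliques of size at least $\rho$. Assume that in every $S'\subseteq S_i$ with $|S'|\ge|S_i|/\rho$, at most $\kappa_0|S'|^2/2$ pairs of distinct points lie in another $S_j$. Then
\[ \sum_i|S_i|^2\lesssim\rho^{-\gamma}\,\Phi\,n^{4-2/d}. \]
\end{lemma}
\begin{proof}
Let $S_i$ lie in the graph of the isometry $g_i$. Set $D_{d+1}=1$ and $D_j=\lceil\rho^{3\gamma}D_{j+1}^{3d}\rceil$ for $j=d,\ldots,1$. Then $D_1\lesssim\rho^{O(\gamma)}$.

We construct varieties $Y_{i,j}\subset\CC^{d+1}$ of dimension at most $j$, starting with the Zariski closure $Y_{i,d}$ of $\MM$. Given all $Y_{i,j}$, take a generic real linear map $\pi_j$ to $\RR^j$. It is injective on $\pts$, and both $\pi_j$ and $\pi_jg_i$ are dominant on every $j$-dimensional component of $Y_{i,j}$. Let $f_j$ be a partitioning polynomial for $\pi_j(\pts)$ with parameter $D_j$, and set
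\[ Y_{i,j-1}=\{a\in Y_{i,j}:\ f_j(\pi_ja)\,f_j(\pi_jg_ia)=0\}. \]
The cells of $f_j$ define parts of $\pts$ of size $O(n/D_j^j)$, which do not depend on $i$.

The points $(a,g_ia)\in S_i$ with $a\in Y_{i,j}\setminus Y_{i,j-1}$ form \emph{level} $j$ of $S_i$. Group them into classes according to the parts that contain $a$ and $g_ia$. By the Barone--Basu bound, there are at most $L_j\approx D_{j+1}^dD_j^j$ classes. For small $\gamma$ and large $\rho_0$, both $L_j$ and $|Y_{i,0}|$ are at most $\sqrt\rho$. So some level contains at least $|S_i|/(2d)$ points, and we assign $S_i$ to this level.

At least half of these points lie in classes $S'$ of size at least $|S_i|/(4dL_j)\ge\max\{n_0,|S_i|/\rho\}$. By Lemma \ref{le:Ramsey} and the assumption, each such class has at least $\kappa_0|S'|^2/2$ short pairs that lie in no other clique. Thus $S_i$ has $\gtrsim|S_i|^2/L_j$ such pairs. By \eqref{eq:Short}, the cliques assigned to level $j$ satisfy
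\[ \sum_i|S_i|^2\lesssim L_jD_j^{-j(2-2/d)}\,\Phi n^{4-2/d}\lesssim D_{j+1}^dD_j^{-1/3}\,\Phi n^{4-2/d}\le\rho^{-\gamma}\,\Phi n^{4-2/d}. \]
Summing over the $d$ levels completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:Main}}

Let $\pts$ be a set that attains $\Phi$, let $n=|\pts|$, and let $A_0=n^{2/d}$. Assume for contradiction that $\Phi$ exceeds a large constant. In particular, $A_0\ge2$.

\parag{Passing to a sparse set.}
As long as the remaining set is not $A_0$-sparse, choose an irreducible variety $W_i$ of smallest dimension that violates the definition, and remove the set $\pts_i$ of remaining points on it. Let $\pts_0$ be the final set. We have $\dim W_i\ge1$, so $|\pts_i|\ge3$. For $b\in\pts_i$ with $i\ge1$, let $H_b$ be the axis defined by $b$ and two other points of $\pts_i$. For $b\in\pts_0$, let $H_b=\emptyset$.

If $(a,b)$ is ordinary and $b\in\pts_i$ with $i\ge1$, then the sphere around $a$ through $b$ does not contain $\pts_i$. By B\'ezout's theorem and the minimality of $\dim W_i$, the number of points of $\pts_i$ on this sphere is at most
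\[ 2A_0^{\dim W_i-1}\deg W_i\le2|\pts_i|/A_0. \]
So among the ordinary pairs that are not inside $\pts_0$, every distance occurs at most $4n^2/A_0$ times. These pairs form at most $4n^4/A_0=4n^{4-2/d}$ quadruples. The triangle inequality in $\ell^2$ gives
\[ Q^*(\pts)^{1/2}\le Q(\pts_0)^{1/2}+2n^{2-1/d}, \]
and hence $Q(\pts_0)\gtrsim\Phi n^{4-2/d}$.

\parag{Passing to flats.}
Apply Lemma \ref{le:Embed} to $\pts_0$. The resulting set $S$ has $N\le A_0^d$ points, and its cliques have at most $n\le A_0^{d-1}$ points. Take the coordinates of Corollary \ref{co:Coordinates}, so that $m(S)$ is $A$-sparse for some $A\approx A_0$. The set $S$ has $\gtrsim\Phi n^{4-2/d}\approx\Phi A^{2d-1}$ null pairs.

The points of $S$ on the line through a null pair form a clique, and two such cliques share no pair. By Lemma \ref{le:Cliques} with a large constant $\rho$, at most half of the null pairs lie on lines with at least $\rho$ points. Choosing at most one pair from each of the other lines, we obtain a set $X_0$ of $\approx\Phi A^{2d-1}$ distinct points $x(y,y')$.

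\parag{The contradiction.}
Apply Lemma \ref{le:Frame} to $X_0$ with $\eta=\min\{\gamma/4,1/(4d)\}$. We get a subset $X$ with a tight frame, where
\[ |X|\gtrsim\lambda^{-\eta}\Phi A^{2d-1}\qquad\text{and}\qquad\lambda\approx\Phi^{1/(2d-1)}A/\delta_1. \]
Apply Theorem \ref{th:Structure} with $r=d-1$ and $c_0=0$. It gives $\delta_1\le t\lesssim\lambda^\eta A/\Phi$. Therefore $\lambda^{1+\eta}\gtrsim\Phi$, so $\lambda$ is large and $B\lesssim\lambda^\eta A$. By Corollary \ref{co:Coordinates}(c) we have $N_1\lesssim\delta_1A^{d-1}$, and so $\Delta\lesssim\delta_1B^{2d-2}$. It follows that
\[ \frac{|X|}{\Delta}\gtrsim\lambda^{-(2d-1)\eta}\,\frac{\Phi A}{\delta_1}\gtrsim\lambda^{1/2}. \]
The second alternative of the theorem holds, with cliques of size $|S_i|\gtrsim\lambda^{1/2}B^u$.

Let $\rho=\lambda^{1/3}$. A subset $S'\subseteq S_i$ with $|S'|\ge|S_i|/\rho$ has $\gtrsim\lambda^{1/6}B^u$ points. We may thus apply Lemma \ref{le:Beck} inside the real flat $\Pi_i$ to $m(S')$ and $h_i$, with $\eps=\kappa_0/2$ and with $O(B)$ in place of $A$. By property (iii), the hypothesis of Lemma \ref{le:Cliques} is satisfied. We obtain
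\[ \lambda^{-\eta}\Phi A^{2d-1}\lesssim|X|\lesssim\sum_i|S_i|^2\lesssim\lambda^{-\gamma/3}\Phi A^{2d-1}. \]
Since $\eta\le\gamma/4$, this forces $\lambda=O(1)$, and so $\Phi=O(1)$. This contradiction proves Theorem \ref{th:Main}. \qed

\subsection{Proofs of Theorems \ref{th:Energy} and \ref{th:Rich}}

\begin{proof}[Proof of Theorem \ref{th:Energy}]
Take the axes from Theorem \ref{th:Main}. A nonempty axis $H_b$ is a $(d-2)$-flat, so its points at a given distance from $b$ lie on a $(d-3)$-sphere. Thus every distance occurs at most $2Mn$ times among the pairs that are not ordinary, and these pairs form at most $2Mn^3$ quadruples. The triangle inequality in $\ell^2$ completes the proof. When $d=3$ we may take $M=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Rich}]
By \cite[Theorem 6.1]{BES}, the flats of $\flats_\pts$ are the intersections of a generic $(2d-1)$-flat with flats
\[ L_{ap}=\{(\Xi,z):\ \Xi(a+p)+2z=a-p\},\qquad(a,p)\in\pts^2. \]
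Here $\Xi$ is a skew-symmetric $d\times d$ matrix and $z\in\RR^d$.

Consider the flats through a $k$-rich point. For these, $a-p$ is a fixed affine function of $a+p$ with a skew-symmetric linear part. So the points $(a,p)$ form a clique, and $k\le n$. If three of the points $a+p$ were not collinear, then the intersection of their flats $L_{ap}$ would have codimension $d+(d-1)+(d-2)>2d-1$, and would miss the generic flat. Hence the points $(a,p)$ lie on a line. This line determines the rich point, since two of the flats meet at most once and the equations are affine in $(a,p)$. It suffices to bound the number $m_k$ of lines that contain a clique of $k$ points of $\pts^2$.

For $2\le k\le5$ we have $m_k\le Q(\pts)$, and Theorem \ref{th:Energy} applies. Let $k\ge6$. Order $\pts$ by a generic linear function, and split it into $R=\lceil k/24\rceil$ consecutive parts of size $O(n/R)$. Along one of our lines both $a$ and $p$ move monotonically, so its points fall into at most $2R-1$ products of two parts. The line therefore contains $\gtrsim k$ disjoint sets of six points, each set inside one product.

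Each of the twelve axes associated with such a set misses its own point, and so meets the corresponding line of $\RR^d$ at most once. Thus at least one of the fifteen unordered pairs is short. Since $\Phi=O(1)$, \eqref{eq:Short} gives $km_k\lesssim n^{4-2/d}k^{-2+2/d}$. That is, $m_k\lesssim N^{(2d-1)/d}/k^{(3d-2)/d}$.
\end{proof}

\end{document}
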